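\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{subsection}
\makeatletter
\let\c@equation\c@subsubsection
\makeatother

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\diag}{\mathrm{Diag}}
\DeclareMathOperator{\simc}{sim}
\DeclareMathOperator{\spec}{Spec}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
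\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\iw}{\mathfrak{i}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\lam}{\lambda}
\newcommand{\nba}{\nabla}
\newcommand{\til}{\widetilde}
\newcommand{\tilz}{\widetilde{z}}
\newcommand{\ov}{\overline}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\DB}[1]{\llbracket#1\rrbracket}
\newcommand{\DP}[1]{(\!(#1)\!)}

\title{Weighted tangent cones, local models, and potentially crystalline deformation rings for $\GSp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of H.~Lee's theorem that the local models of tamely potentially crystalline stacks for $\GSp_4$ are unibranch at torus fixed points, and that the deformation rings of tame residual representations are domains. In both cases a weighted tangent cone has a single component of top dimension, which is generically reduced and comes from a flag variety. The proof uses no normalization, no Elkik approximation, and no automorphic input. For regular Hodge types it replaces the inexplicit genericity hypothesis by an explicit linear bound. It applies equally to $\GSp_n$ and $\GL_n$.
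\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}
A module produced by Taylor--Wiles--Kisin patching is supported on a union of irreducible components of a local deformation space, so it is valuable to know when there is only one component. Let $K/\Qp$ be finite and unramified. Le--Le Hung--Levin--Morra \cite{LLHLM} proved that the potentially crystalline deformation rings of a tame $\rhobar:G_K\to\GL_n(\F)$, with regular Hodge type and sufficiently generic tame inertial type, are domains or zero. They deduced this from the unibranch property of certain local models at their torus fixed points.

Lee \cite{Lee} proved the corresponding statements for $\GSp_4$. The unibranch theorem \cite[Theorems 1.3.1 and 3.4.1]{Lee} and its consequence for deformation rings \cite[Corollary 1.3.2]{Lee} are the basis of his results on the Breuil--M\'ezard conjecture, Serre weights, and modularity lifting. These are the statements that we reprove. We neither use nor revisit his results on the symplectic Emerton--Gee stack.

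\subsection{Local models and deformation rings}
Let $G$ be $\GSp_n$ with $n$ even, or $\GL_n$, with diagonal torus $T$ and $\ft=\operatorname{Lie}T$. The setting of \cite{Lee} is $G=\GSp_4$, where $\ft=\A^3$. Let $\cJ$ be a finite set and $\lam=(\lam_j)_{j\in\cJ}$ a tuple of dominant cocharacters of $T$, viewed as elements of $\Z^n$. Put
\[
h=\max_j(\lam_{j,1}-\lam_{j,n}).
\]
Let $\cO$ be the ring of integers of a finite extension of $\Qp$. We call $a\in\ft(\cO)$ \emph{$h$-generic} if $\alpha(a)-l\in\cO^\times$ for all roots $\alpha$ and all integers $|l|\le h$. For $\bfa\in\ft(\cO)^\cJ$, the local model $M_\cJ(\lam,\nba_\bfa)$ and its affine charts $U(\tilz,\lam,\nba_\bfa)$ are recalled in \S\ref{sub:charts}.

\begin{thm}\label{thm:unibranch}
There is a non-empty open subscheme $U_\lam\subset\ft_\Z^\cJ$, depending only on $\lam$, with the following property. Let $\bfa\in U_\lam(\cO)$ and let $\tilz$ be a $T^\cJ$-fixed point in the special fiber of $M_\cJ(\lam,\nba_\bfa)$.
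\begin{enumerate}
\item The completed local ring of $M_\cJ(\lam,\nba_\bfa)$ at $\tilz$ is a domain. In particular, $M_\cJ(\lam,\nba_\bfa)$ is unibranch at $\tilz$.
\item The $p$-adic completion of $\cO(U(\tilz,\lam,\nba_\bfa))$ is a domain.
\end{enumerate}
If $\lam$ is regular, it suffices that $p>h$ and that every $\bfa_j$ is $h$-generic.
\end{thm}

This contains \cite[Theorem 3.4.1]{Lee}, where the open set is inexplicit and also depends on the ramification of $\cO$. The last condition holds for the parameter $\bfa_\tau$ of any $h$-generic tame inertial type $\tau$ (see \S\ref{sub:BK}), which gives \cite[Theorem 1.3.1]{Lee}.

\begin{thm}\label{thm:domain}
Let $K/\Qp$ be finite and unramified, $\lam$ a regular Hodge type, and $\tau$ a $\max\{2h,h+2\}$-generic tame inertial type valued in $G$. If $\rhobar:G_K\to G(\F)$ is tame, then the potentially crystalline framed deformation ring $R_{\rhobar}^{\lam,\tau}$ is a domain or zero.
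\end{thm}

For $\GSp_4$ the bound is $2h$, and we recover \cite[Corollary 1.3.2]{Lee}. For $\GL_n$, it was conjectured in \cite[\S1.3]{LLHLM} that a combinatorial genericity condition of this kind suffices.

\subsection{The method and earlier work}
The proof of Theorem \ref{thm:unibranch} in \cite{LLHLM,Lee} begins in equal characteristic, where $-p$ is replaced by a variable $t$ and a $\Gm$-action contracts each chart to its fixed point. The result is carried to mixed characteristic by normalizing a ramified base change of a universal model and spreading out normality. Products require a further construction of sections through the fixed points. Theorem \ref{thm:domain} is then obtained from Elkik's approximation theorem and a count of components, which needs lifts constructed by patching.

We use the weights of the $\Gm$-action to \emph{filter} the mixed characteristic ring itself, giving the uniformizer a positive weight. On the associated graded cone the uniformizer becomes a variable $\pi$. The locus $\pi=0$ has too small a dimension, and the locus $\pi\neq0$ is open in the product of a flag variety, $\Gm$, and an affine space. So the cone has one top-dimensional component, of multiplicity one, and the ring has one minimal prime. This treats all factors of the product at once. It also applies directly to deformation rings, because the error term in the monodromy condition has higher weight and vanishes on the cone.

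The charts and the $\Gm$-action are due to Le--Le Hung--Levin--Morra \cite[\S3.2, Lemma 3.4.7]{LLHLM}. Lemmas \ref{lem:flags} and \ref{lem:special} are versions of their Proposition 3.3.4 and of the upper bound in their Theorem 4.2.4, and we include short proofs. The first rests on the familiar description of the fixed points of loop rotation, used for crystalline representations in \cite{BLL}. Lemma \ref{lem:cone} is a standard application of deformation to the normal cone. In \S\ref{sec:galois} we quote the theory of Breuil--Kisin modules for $\GL_n$ and the dimension formula for deformation rings. Lemmas \ref{lem:symplectic} and \ref{lem:true} are variants of arguments in \cite[\S4.2]{Lee} and \cite[\S7.1]{LLHLM}. The new step is Proposition \ref{prop:criterion}.

Some of the applications have since been approached differently. Feng--Le Hung \cite{FLH} prove Breuil--M\'ezard relations under explicit genericity by a homological method that avoids the unibranch property. Le--Le Hung--Lee \cite{LLL} study Serre weights for $\GSp_4$ using computations on particular charts.

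\subsubsection*{Organization of the paper}
In \S\ref{sec:monodromy} we describe the monodromy condition where $t\ne0$ and where $t=0$. In \S\ref{sec:unibranch} we prove a criterion for integrality and deduce Theorem \ref{thm:unibranch}. In \S\ref{sec:galois} we check the same criterion for deformation rings.

\subsection{Notation}
Let $p>2$ and $n\ge 2$. Let $E/\Qp$ be finite, with ring of integers $\cO$, uniformizer $\varpi$, residue field $\F$, and ramification index $e$. We define $\GSp_n$ by $g^\top Jg=\simc(g)J$, where $J$ is antidiagonal with entries $1,\dots,1,-1,\dots,-1$. Let $\fg=\operatorname{Lie}G$, let $\Phi^+$ be the set of positive roots for the upper triangular Borel subgroup, and let $T_n$ be the diagonal torus of $\GL_n$. Weyl group elements are represented by signed permutation matrices, chosen in $\Sp_n$ when $G=\GSp_n$. The nonzero entry in column $k$ of $w$ is in row $w(k)$. We write $\Fl_{\lam_j}=P_{\lam_j}\backslash G$ for the partial flag variety of $\lam_j$, $d_j$ for its dimension, and $d=\sum_jd_j$.

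\section{The monodromy condition}\label{sec:monodromy}

\subsection{Local models and their charts}\label{sub:charts}
Let $S$ be a Noetherian $\Z[t]$-algebra, let $v$ be a variable, and put $u=v-t$. A prime denotes $d/dv$. For matrices $g$ and $C$, with $g$ invertible, set
\[
\nba_C(g)=vg'g^{-1}+gCg^{-1},\qquad\text{so that}\qquad \nba_C(g_1g_2)=\nba_{\nba_C(g_2)}(g_1).
\]
The global affine Grassmannian $\Gr_G$ is the sheaf quotient $L^+\mathcal G\backslash L\mathcal G$, where $L\mathcal G(S)$ and $L^+\mathcal G(S)$ consist of the elements of $G(S\DP u)$ and $G(S\DB u)$ that are upper triangular modulo $v$. It is ind-projective \cite{PZ}, so the monomorphism $\Gr_G\to\Gr_{\GL_n}$ is a closed immersion. It is the affine Grassmannian where $t\neq0$ and the affine flag variety where $t=0$. We take $t=-p$ in $\cO$-algebras unless another value is specified.

The local model $M(\lam_j,\nba_{\bfa_j})$ is the closure in $\Gr_{G,\cO}$ of the subscheme of the Schubert cell of $u^{\lam_j}$ in $\Gr_{G,E}$ on which $\nba_{\bfa_j}(g)$ has at most a simple pole at $u=0$. We write
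\[
M=M_\cJ(\lam,\nba_\bfa)=\prod_jM(\lam_j,\nba_{\bfa_j}).
\]
It is $\cO$-flat. Multiplying $g$ by a power of $u$, we may and do assume that $\lam_{j,n}=0$, so that $\lam_j\in[0,h]^n$. We also assume $h\ge1$, since otherwise $M=\spec\cO$.

The $T$-fixed points of the affine flag variety are the classes of the matrices $\tilz=wv^\nu$. Let $\cV(\tilz)(S)$ be the set of $g$ such that $gu^{-\nu}$ lies in $\GL_n(S[u^{-1}])$ and is upper triangular modulo $v/u$, and $gu^{-\nu}w^{-1}$ is lower unipotent modulo $u^{-1}$. The entries of such a matrix are finite sums
\begin{equation}\label{eq:chart}
g_{ik}=v^{\delta_{i>k}}\sum_{l\,\le\,\nu_k-\delta_{i>k}-\delta_{i<w(k)}}c_{ikl}\,u^l,
\end{equation}
in which the top coefficient is the sign $w_{ik}$ when $i=w(k)$. We call the other $c_{ikl}$ the \emph{coordinates} of $g$. The point $\tilz$ is given by the vanishing of $t$ and all the coordinates. By \cite[\S3.2]{LLHLM}, the map $\cV(\tilz)\to\Gr_{\GL_n}$ is a monomorphism, and it is an open immersion once one fixes the order of the determinant and bounds the order of the poles on both sides.

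For $n$ even and $q\in\Z$, put $\theta_q(g)=u^qJ^{-1}g^{-\top}J$. Since $\theta_0$ preserves both triangular Borel subgroups, $\theta_q$ acts on $\Gr_{\GL_n}$ and carries $\cV(\tilz)$ to $\cV(\theta_q(\tilz))$. If $\tilz$ comes from $\GSp_n$ and $q=\nu_1+\nu_n$, then $\theta_q(\tilz)=\tilz$.

For $\tilz$ coming from $G$ with $\nu\in[0,h]^n$, let $\cU(\tilz)\subset\cV(\tilz)$ be the affine $\Z[t]$-scheme of finite type defined by
\[
c_{ikl}=0\ \ (l<0),\qquad \det g=\det(w)\,u^{\sum\nu_k},\qquad u^hg^{-1}\in M_n(S[v]),
\]
and, if $G=\GSp_n$, by $g^\top Jg=u^qJ$, that is, $\theta_q(g)=g$.

For a fixed point $\tilz=(\tilz_j)$ of $M_\F$, the chart $U(\tilz,\lam,\nba_\bfa)$ is the open subscheme $M\cap\prod_j\cV(\tilz_j)$ of $M$. It is a closed subscheme of $\prod_j\cU(\tilz_j)_\cO$. Indeed, by flatness the equations can be checked on the generic fiber. There the pole bounds follow from $\lam_j\in[0,h]^n$, and $\theta_q(g)=g$ because both sides lie in $\cV(\tilz_j)$ and have the same class. The pole bounds at the point $\tilz_j$ give $\nu\in[0,h]^n$. In particular this chart is the one used in \cite{Lee}.

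For $g\in\cU(\tilz)(S)$ and $C\in M_n(S[v])$ we consider the condition
\[
u\nba_C(g)\text{ lies in $M_n(S[v])$ and is upper triangular modulo $v$.}\tag{$\star_C$}
\]
It is given by polynomial equations in $t$, the coordinates of $g$, and the coefficients of $C$. If $t$ is a nonzerodivisor and $C(0)$ is diagonal, its first half implies its second half, because the value at $v=0$ in $M_n(S[1/t])$ is $-t\,g(0)C(0)g(0)^{-1}$.

Finally, we grade $\cU(\tilz)$ by
\[
\deg t=n,\qquad\deg c_{ikl}=n(\nu_k-\delta_{i>k}-l)+i-w(k).
\]
By \eqref{eq:chart}, \emph{every coordinate has positive degree}. For $x\in S^\times$, replace $t$ by $t/x^n$ and each coordinate $c$ by $c/x^{\deg c}$. The resulting matrix is
\[
\til g(v)=\Delta(x)^{-1}g(x^nv)\gamma(x),\qquad\Delta(x)=\diag(x^i)_i,\quad\gamma(x)=\diag(x^{w(k)-n\nu_k})_k.
\]
As $\Delta$ and $\gamma$ are cocharacters of $T$, this defines a $\Gm$-action on $\cU(\tilz)$. Moreover,
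\begin{equation}\label{eq:scaling}
\nba_{\til C}(\til g)(v)=\Delta(x)^{-1}\nba_C(g)(x^nv)\Delta(x),\qquad\text{where }\til C(v)=\gamma(x)^{-1}C(x^nv)\gamma(x).
\end{equation}
Thus $g$ satisfies $(\star_C)$ if and only if $\til g$ satisfies $(\star_{\til C})$.

\subsection{The locus $t\neq0$}
Let $\Lambda_0=S\DB u^n$, viewed as row vectors. Let $\cL$ be the projective scheme of $S\DB u$-modules $u^h\Lambda_0\subset\Lambda\subset\Lambda_0$ with $\Lambda_0/\Lambda$ locally free over $S$. By \S\ref{sub:charts}, the map $g\mapsto(t,\Lambda_0g)$ is an immersion of $\cU(\tilz)[1/t]$ into $\Gm\times\cL$. The \emph{type} of a field-valued point of $\cL$ is the tuple of exponents of its elementary divisors.

Suppose that $t\in S^\times$. For $C\in M_n(S[v])$, let $\cL^C\subset\cL_S$ be the closed subscheme of lattices stable under
\[
\partial(y)=u\,(y'+v^{-1}yC).
\]
The lattice $\Lambda_0g$ lies in $\cL^C$ exactly when $\nba_C(g)$ has at most a simple pole.

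\begin{lemma}\label{lem:flags}
If $t\cdot h!\in S^\times$, then $\cL^C$ is a disjoint union of partial flag varieties of $\GL_{n,S}$, one for each type. In particular, the type is locally constant on $\cL^C$. When $G=\GSp_n$, a point $\Lambda_0g\in\cL^C(S')$ of type $\lam_j$ with $g^\top Jg\in u^qS'\DB u^\times J$ lies in the closed subscheme $\Fl_{\lam_j}$ of symplectic flags.
\end{lemma}

\begin{proof}
The operator $\partial$ preserves $u^l\Lambda_0$ and acts by $l$ on $u^l\Lambda_0/u^{l+1}\Lambda_0=S^n$. The differences of $0,\dots,h-1$ are units, so $\Lambda_0/u^h\Lambda_0$ is the direct sum of eigenspaces $V_0,\dots,V_{h-1}$, each identified with $S^n$. Since $\partial u=u(\partial+1)$, multiplication by $u$ maps $V_l$ to $V_{l+1}$, and it is the identity of $S^n$ for $l<h-1$. After any base change, a subbundle stable under $\partial$ and $u$ is therefore the same as a chain of subbundles $\Fil_0\subset\dots\subset\Fil_{h-1}$ of the trivial bundle of rank $n$. Here $\Fil_l$ is the reduction of $\Lambda_0\cap u^{-l}\Lambda$ modulo $u$, and for type $\lam_j$ its rank is $\#\{i:\lam_{j,i}\le l\}$.

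In the symplectic case, comparing determinants gives $q=\lam_{j,i}+\lam_{j,n+1-i}$. The form takes values in $u^qS'\DB u$ on $\Lambda$, so $\Fil_l$ is orthogonal to $\Fil_{q-1-l}$. Their ranks add up to $n$, so the flag is symplectic.
\end{proof}

\begin{cor}\label{cor:generic}
We have $M_E\simeq\prod_j\Fl_{\lam_j,E}$. The completed local rings of $M$ at closed points are $\cO$-flat, reduced, and equidimensional of dimension $1+d$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:flags}, the locus defining $M(\lam_j,\nba_{\bfa_j})$ is a subscheme of $\Fl_{\lam_j,E}$. For $k\in G(\ov E)$, the matrix $g=u^{\lam_j}k\,(1+u/t)^{-\bfa_j}$ satisfies $\nba_{\bfa_j}(g)=(v/u)\diag(\lam_j)$, and its flag is the translate by $k$ of the flag of $u^{\lam_j}$. So this subscheme contains every point of the reduced scheme $\Fl_{\lam_j,E}$, and equals it. Hence $M$ is integral, flat and projective of relative dimension $d$. The last assertion follows because $M$ is excellent.
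\end{proof}

\subsection{The locus $t=0$}\label{sub:special}

\begin{lemma}\label{lem:special}
Let $a\in\ft(\F)$ be the reduction of an $h$-generic element. The closed subscheme of $\cU(\tilz)_\F$ defined by $t=0$ and $(\star_a)$ has dimension at most $\#\Phi^+$.
\end{lemma}

\begin{proof}
Let $\cI$ be the Iwahori subgroup of $G$ and $\iw$ its Lie algebra. Our scheme injects into the affine flag variety. It lands in the finitely many cells $\cI\backslash\cI y\cI$ where $y$ is a monomial matrix with exponents in $[0,h]$. Let $Y$ be the closed subscheme of such a cell defined by $v\nba_a(g)\in\iw$. The $\Gm$-action $g(v)\mapsto\Delta(x)^{-1}g(x^nv)\Delta(x)$ preserves $Y$. As $x\to0$ it contracts $\cI$ to $T$, and hence the cell to $y$. So every component of $Y$ contains $y$, and $\dim Y\le\dim T_yY$.

For a root vector $e_\alpha$, let $l_\alpha$ be the least integer with $v^{l_\alpha}e_\alpha\in y^{-1}\iw y$. Then $l_\alpha\le h+1$ and $l_\alpha+l_{-\alpha}=1$. The tangent space $\iw/(\iw\cap y^{-1}\iw y)$ of the cell has as a basis the vectors $v^le_\alpha\in\iw$ with $l<l_\alpha$, all of which have $0\le l\le h$. The point $y(1+\varepsilon X)$ lies in $Y$ exactly when
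\[
v\,(vX'+[X,a])\in y^{-1}\iw y.
\]
The operator $X\mapsto vX'+[X,a]$ multiplies $v^le_\alpha$ by $l-\alpha(a)\ne0$. Thus $T_yY$ is spanned by the basis vectors with $l=l_\alpha-1$. Such a vector exists only if $l_\alpha\ge1$, which holds for only one of $\alpha$ and $-\alpha$.
\end{proof}

We now define $U_\lam=\prod_jU_j$, with $U_j\subset\ft_{\Z[1/h!]}$ open and non-empty. For $\bfa_j\in U_j(\cO)$ we also define a $\Gm$-stable closed subset $Z_j$ of the fiber of $\cU(\tilz_j)_\F$ at $t=0$ such that
\begin{equation}\label{eq:dimZ}
\dim Z_j\le d_j.
\end{equation}

If $\lam_j$ is regular, let $U_j$ be the $h$-generic locus and $Z_j$ the set in Lemma \ref{lem:special} for $a=\ov\bfa_j$.

If $\lam_j$ is not regular, let $W^\circ\subset\cU(\tilz_j)\times\ft_{\Z[1/h!]}$ be the locus of $(g,a)$ where $t\neq0$, the condition $(\star_a)$ holds, and $\Lambda_0g$ has type $\lam_j$. Let $W$ be its closure and $W_0=W\cap\{t=0\}$. These sets are $\Gm$-stable by \eqref{eq:scaling}. Over the generic point of $\ft_\Z$, the fiber of $W^\circ$ has dimension at most $1+d_j$ by Lemma \ref{lem:flags}, so the fiber of $W_0$ has dimension at most $d_j$. Fiber dimension is constructible, so the latter bound holds over a non-empty open set $U_j$. We choose one that works for all of the finitely many $\tilz_j$, and let $Z_j$ be the fiber of $W_0$ over $\ov\bfa_j$.

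\section{The unibranch property}\label{sec:unibranch}

\subsection{Weighted tangent cones}
Let $(R,\fm)$ be a Noetherian local ring. Choose generators $x_i$ of $\fm$ and integer weights $m_i\ge1$. The \emph{Rees algebra} and the \emph{weighted tangent cone} are
\[
\til R=R[\sigma,\,x_i/\sigma^{m_i}]\subset R[\sigma^{\pm1}]\qquad\text{and}\qquad\spec\til R/\sigma.
\]

\begin{lemma}\label{lem:cone}
The cone has dimension $N=\dim R$. Suppose that $R$ is reduced and equidimensional, that the cone has only one irreducible component of dimension $N$, and that the cone is reduced at the generic point $\xi$ of this component. Then $R$ is a domain.
\end{lemma}

\begin{proof}
We have $\til R/\sigma=\bigoplus_kF^k/F^{k+1}$, where $F^k$ is the ideal generated by the monomials in the $x_i$ of weight at least $k$. Since $F^{k\max m_i}\subset\fm^k\subset F^k$, the length of $R/F^k$ has order of growth $k^N$. This proves the first claim.

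For a minimal prime $\fp$ of $R$, let $\til\fp$ be the kernel of $\til R\to(R/\fp)[\sigma^{\pm1}]$. Then $\til R/\til\fp$ is the Rees algebra of $R/\fp$. By the first claim, the closed subset $V(\til\fp,\sigma)$ of the cone has dimension $N$, so $\til\fp\subset\xi$. The maximal ideal of $\til R_\xi$ is generated by the nonzerodivisor $\sigma$, so $\til R_\xi$ is a discrete valuation ring. It has only one prime not containing $\sigma$. Hence $\til\fp$ is unique, and so is $\fp=\til\fp\cap R$.
\end{proof}

\subsection{A criterion for integrality}

\begin{prop}\label{prop:criterion}
Let $\bfa\in U_\lam(\cO)$ and $r\ge0$. Let $(R,\fm)$ be a reduced, $\cO$-flat Noetherian local $\cO$-algebra with residue field $\F$, equidimensional of dimension $N=1+d+r$. Suppose that $g_j\in\cU(\tilz_j)(R)$ and $C_j\in M_n(R[v])$, for $j\in\cJ$, satisfy the following conditions.
\begin{enumerate}
\item The ideal $\fm$ is generated by $\varpi$, the coordinates of the $g_j$, and $r$ further elements $y_1,\dots,y_r$.
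\item We have $C_j\equiv\bfa_j$ modulo $v\,(p,v)^h$, and $C_j=\bfa_j$ if $\lam_j$ is not regular.
\item The matrix $\nba_{C_j}(g_j)$ has at most a simple pole at $v=-p$, and $\Lambda_0g_j$ has type $\lam_j$ at the closed points of $\spec R[1/p]$.
\end{enumerate}
Then $R$ is a domain.
\end{prop}

\begin{proof}
Give $\varpi$ weight $n$, each coordinate $c$ weight $e\deg c$, and each $y_i$ weight $1$. Let $\til R$ be the Rees algebra and $X=\spec\til R/\sigma$. Write $-p=u_0\varpi^e$ with $u_0\in\cO^\times$, and put
\[
x=\sigma^e,\qquad\pi=\varpi/\sigma^n,\qquad\til t=-p/x^n=u_0\pi^e.
\]

\emph{Step 1: rescaling.} Since $R$ is flat, $g_j$ satisfies $(\star_{C_j})$. Rescale it by $x\in R[\sigma^{\pm1}]^\times$ as in \S\ref{sub:charts}, obtaining $\til g_j$ and $\til C_j$ with parameter $\til t$. The coordinates of $\til g_j$ lie in $\til R$ by the choice of weights. As $p\in x^n\til R$, condition (2) shows that $C_j(x^nv)-\bfa_j$ is divisible by $x^{n(h+1)}$ in $M_n(\til R[v])$. Conjugation by $\gamma(x)$ fixes $\bfa_j$ and divides each entry by at most $x^{nh+n-1}$. Hence
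\[
\til C_j\in\bfa_j+xM_n(\til R[v]).
\]
The equations of $\cU(\tilz_j)$ and of $(\star_{\til C_j})$ hold for $\til g_j$ in $R[\sigma^{\pm1}]$, and therefore in its subring $\til R$. In particular, $\til g_j$ satisfies $(\star_{\ov\bfa_j})$ on $X$. By (1), the functions $\pi$, $\til g_j$, and $y_i/\sigma$ define a closed immersion
\begin{equation}\label{eq:embedding}
X\hookrightarrow\Big(\prod_j\cU(\tilz_j)_{\F[\pi]}\Big)\times\A^r,
\end{equation}
where the product is taken over $\F[\pi]$ and $t=\ov u_0\pi^e$.

\emph{Step 2: the locus $\pi\neq0$.} By Lemma \ref{lem:flags}, the type of $\Lambda_0\til g_j$ is locally constant on $\spec\til R[1/\pi]$. By (3), it equals $\lam_j$ on the dense open subset $\spec R[1/p][\sigma^{\pm1}]$. So it is $\lam_j$ throughout $\spec\til R[1/\pi]$, including where $\sigma=0$. Now \eqref{eq:embedding} and Lemma \ref{lem:flags}, applied with $S=\F[\pi^{\pm1}]$ and $C=\ov\bfa_j$, give an immersion
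\[
X[1/\pi]\hookrightarrow\Gm\times\prod_j\Fl_{\lam_j,\F}\times\A^r.
\]
The target is integral of dimension $N$.

\emph{Step 3: the locus $\pi=0$.} On the locus $\pi=0$ in $X$, the matrix $\til g_j$ takes values in $Z_j$. For regular $\lam_j$ this is the condition $(\star_{\ov\bfa_j})$. Otherwise $\til C_j=\bfa_j$, and $(\til g_j,\bfa_j)$ maps the dense open subset $\spec\til R[1/\pi]$ of $\spec\til R$ into $W^\circ$, hence maps $\spec\til R$ into $W$. By \eqref{eq:dimZ} and \eqref{eq:embedding}, the locus $\pi=0$ in $X$ has dimension at most $d+r=N-1$.

Since $\dim X=N$, it follows that $X[1/\pi]$ has dimension $N$. The immersion in Step 2 is then open, so $X[1/\pi]$ is integral. Its closure is the only $N$-dimensional component of $X$, and Lemma \ref{lem:cone} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unibranch}}
Let $R$ be the completed local ring of $M$ at $\tilz$, and let $g_j$ be the universal matrices on the chart. By Corollary \ref{cor:generic} and the definition of $M$, Proposition \ref{prop:criterion} applies with $r=0$ and $C_j=\bfa_j$. This proves (1).

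Let $A$ be the $p$-adic completion of $\cO(U(\tilz,\lam,\nba_\bfa))$. Its completions at maximal ideals are completed local rings of $M$. So by Corollary \ref{cor:generic}, $A$ is reduced, and $V(\fq,\varpi)$ has dimension $d$ for every minimal prime $\fq$ of $A$. The special fiber of the chart is closed in $\prod_jZ_j$: by flatness, $g_j$ satisfies $(\star_{\bfa_j})$ on the whole chart, and for non-regular $\lam_j$ the chart maps into $W$. By \eqref{eq:dimZ}, $V(\fq,\varpi)$ therefore contains an irreducible component of $\prod_jZ_j$. Such a component is closed and $\Gm$-stable, and the coordinates have positive degree, so it contains $\tilz$. Thus every minimal prime of $A$ lies in the maximal ideal of $\tilz$. The localization of $A$ at this ideal embeds in the domain $R$, so $A$ has only one minimal prime. This proves (2). \qed

\section{Potentially crystalline deformation rings}\label{sec:galois}

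Let $K/\Qp$ be unramified of degree $f$, with its embeddings indexed by $\cJ=\Z/f\Z$, and let $\lam,\tau,\rhobar$ be as in Theorem \ref{thm:domain}. We use the conventions of \cite{LLHLM,Lee} for Hodge and inertial types. Twisting by a crystalline character, we keep the normalization $\lam_{j,n}=0$.

Assume that $R_0=R_{\rhobar}^{\lam,\tau}$ is nonzero. It is $\cO$-flat, reduced, and equidimensional of dimension $1+\dim G+d$ by \cite[Theorem A and \S3.3]{BG}. Enlarging $E$ replaces $R_0$ by a ring $R_0\otimes_\cO\cO'$ containing it, so we do this freely.

\subsection{Breuil--Kisin modules}\label{sub:BK}
Let $\eta=(n-1,\dots,0)$. Recall that $\tau$ is \emph{$m$-generic} if it has a presentation $\tau=\tau(s,\mu+\eta)$, by Weyl group elements $s_j$ and cocharacters $\mu_j$ of $T$, such that
\begin{equation}\label{eq:deep}
m<(\mu_j+\eta)_i-(\mu_j+\eta)_k<p-m\qquad\text{for all $j$ and all $i<k$.}
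\end{equation}
Put $\omega_j=s_j^{-1}v^{\mu_j+\eta}$ and $\bfb_j=v\omega_j'\omega_j^{-1}=s_j^{-1}\diag(\mu_j+\eta)s_j$. The parameter $\bfa=\bfa_\tau\in\ft(\Z_p)^\cJ$ is the unique solution of
\begin{equation}\label{eq:a}
\bfa_j=\bfb_j+p\,s_j^{-1}\bfa_{j-1}s_j.
\end{equation}
If $m\ge h$, then $p>h$ and $\bfa_j\equiv\bfb_j \pmod p$ is $h$-generic, so $\bfa\in U_\lam(\cO)$. From now on $m=\max\{2h,h+2\}$.

Let $R$ be $R_0$ or a power series ring over it, and let $\rho$ be the universal lift, viewed in $\GL_n(R)$. Fontaine's contravariant tensor equivalence attaches to $\rho|_{G_{K_\infty}}$, where $K_\infty=K((-p)^{1/p^\infty})$, an \'etale $\varphi$-module $\cM(\rho)=\bigoplus_j\cM_j$. Each $\cM_j$ is free over $\varprojlim_k(R/\fm^k)\DP v$, and $\varphi(v)=v^p$. A basis $\beta=(\beta_j)$ has Frobenius matrices $F_j$ defined by $\phi(\beta_{j-1})=\beta_jF_j$. We call $\beta$ a \emph{centered gauge basis} if, for some fixed points $\tilz_j$ for $\GL_n$,
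\[
F_j=A_j\omega_j,\qquad A_j=D_jg_j,\qquad D_j\in T_n(R),\qquad g_j\in\cV(\tilz_j)(R),\qquad g_j\equiv\tilz_j\bmod\fm,
\]
and $A_j$ and $u^hA_j^{-1}$ are polynomial in $v$. Given $\tilz_j$, the factor $D_j$ is determined by the top coefficients in \eqref{eq:chart}. We quote the following results for $\GL_n$. None of them depends on the unibranch property or on global methods.

\begin{prop}[Kisin; Le--Le Hung--Levin--Morra]\label{prop:input}
After enlarging $E$, the following hold.
\begin{enumerate}
\item A centered gauge basis exists, and any two differ by an element of $T_n(R)^\cJ$.
\item If $\rho_1,\rho_2$ are specializations of $\rho$ to $\F[\varepsilon]$, then every isomorphism between $\cM(\rho_1)$ and $\cM(\rho_2)$ comes from an isomorphism of $G_K$-representations.
\item Specialize along $R\to\cO_{E'}$ with $E'/E$ finite. Then $\Lambda_0A_j$ has type $\lam_j$ over $E'$. There are matrices $L_j$ of meromorphic functions on the open unit disc, with at most simple poles, located at zeros of the $v^{p^k}+p$ with $k\ge0$, such that $L_j(0)$ is upper triangular and
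\[
L_jF_j=vF_j'+pF_j\varphi(L_{j-1}).
\]
\end{enumerate}
\end{prop}

Here are the references, to be applied to the Artinian quotients of $R$. By \cite[Propositions 7.2.3 and 5.4.3]{LLHLM}, $\cM(\rho)$ comes from a unique Breuil--Kisin module of type $\tau$ and height in $[0,h]$. By \cite[Lemma 5]{Enns} and \cite[Corollary 5.5.8]{LLHLM}, $\rhobar^{\mathrm{ss}}|_{I_K}$ is $(m-h)$-generic, hence multiplicity free, so the tame representation $\rhobar$ is semisimple. Its Breuil--Kisin module then has partial Frobenius matrices in $T_n(\F)\tilz_j$, where $\tilz$ is its shape, an invariant of the module \cite[\S5.5]{LLHLM}. Now (1) is the existence and uniqueness of $\tilz$-gauge bases \cite[Propositions 5.2.7 and 5.4.2]{LLHLM}, and (2) is \cite[Proposition 7.2.11]{LLHLM}. Item (3) is Kisin's theory \cite[\S\S1.2--1.3]{Kis}, written with descent data as in \cite[\S7.1]{LLHLM}. Namely, $-L_j$ is the matrix of his operator $N_\nba$, rescaled to a derivation $\mathcal D$ over $v\,d/dv$ with $\mathcal D\phi=p\phi\mathcal D$. Removing the descent datum makes it upper triangular modulo $v$, just as for $A_j$.

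\subsection{Symplectic bases}
If $G=\GSp_n$, then $\cM(\rho)$ has a perfect alternating pairing with values in $\cN=\cM(\simc\rho)$.

\begin{lemma}\label{lem:symplectic}
There is a centered gauge basis with $\tilz_j$ coming from $G$, $D_j\in T(R)$, and $g_j\in\cU(\tilz_j)(R)$. If $G=\GSp_n$, it can be chosen with Gram matrices $J$ relative to a basis of $\cN$.
\end{lemma}

\begin{proof}
Only $G=\GSp_n$ needs an argument. Let $q_j=\lam_{j,1}+\lam_{j,n}$. The character $\simc\rho$ has Hodge type $(q_j)$ and inertial type $\simc\tau$, so $\cN$ has a basis with Frobenius $\kappa_ju^{q_j}\simc(\omega_j)$, where $\kappa_j\in R^\times$. The Gram matrices $\Gamma_j$ of a centered gauge basis $\beta$ satisfy
\[
F_j^\top\Gamma_jF_j=\kappa_ju^{q_j}\simc(\omega_j)\,\varphi(\Gamma_{j-1}).
\]
Hence the basis $(\beta_j\Gamma_j^{-1}J)$ has Frobenius matrices $\kappa_j\theta_{q_j}(A_j)\omega_j$. This is again a centered gauge basis. Indeed, $\theta_{q_j}$ permutes the charts $\cV$ and their centers, and $\theta_{q_j}(A_j)$ has type $\lam_j$ at all closed points of $\spec R[1/p]$, which gives the pole bounds because $R$ is reduced and flat.

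By Proposition \ref{prop:input}(1), $\Gamma_j$ is thus an alternating antidiagonal matrix over $R$. Rescaling half of the basis vectors makes it $J$. Then $A_j=\kappa_j\theta_{q_j}(A_j)$. Reducing modulo $\fm$ shows that $\tilz_j$ comes from $G$, after adjusting the signs in its representative. Uniqueness of the factorization $A_j=D_jg_j$ gives $\theta_{q_j}(g_j)=g_j$ and $D_j\in T(R)$.
\end{proof}

\subsection{The monodromy operator}

\begin{lemma}\label{lem:true}
For a centered gauge basis, there are $C_j\in M_n(R[v])$ with $C_j\equiv\bfa_j$ modulo $v(p,v)^h$ such that $\nba_{C_j}(g_j)$ has at most a simple pole at $v=-p$.
\end{lemma}

\begin{proof}
On tuples $H$ with $H_j\in\bfa_j+vM_n(R[1/p]\DB v)$, define
\[
\Psi(H)_j=\bfb_j+p\,\omega_j\,\varphi\big(\nba_{H_{j-1}}(A_{j-1})\big)\,\omega_j^{-1}
=\bfa_j+p\,\omega_j\,\varphi\big(\nba_{H_{j-1}}(A_{j-1})-\bfa_{j-1}\big)\,\omega_j^{-1}.
\]
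The two expressions agree by \eqref{eq:a}. The matrix $\nba_{H_j}(A_j)-\bfa_j$ is strictly upper triangular modulo $v$, because $A_j(0)$ is upper triangular.

Put $\zeta=v/p$. Up to a sign and a change of position, the map $Y\mapsto\omega_j\varphi(Y)\omega_j^{-1}$ sends a term $\zeta^l$ in position $(i,k)$ to
\[
p^{(p-1)l+b}\,\zeta^{pl+b},\qquad b=(\mu_j+\eta)_i-(\mu_j+\eta)_k.
\]
Suppose that $l\ge1$, or that $l=0$ and $i<k$. Then $(p-1)l+b\ge m$ by \eqref{eq:deep}, and in particular $pl+b>l$. It follows that $\Psi$ is a $v$-adic contraction of our set of tuples. It has a unique fixed point $H$, and the same holds after any specialization $R\to\cO_{E'}$.

If all $H_j$ lie in $M_n(R\DB\zeta)$, then $\nba_{H_j}(A_j)\in p^{-h}M_n(R\DB\zeta)$, since $u^{-h}=p^{-h}(1+\zeta)^{-h}$. The estimate above then gives
\[
\Psi(H)_j\in\bfa_j+p^{m+1-h}\zeta\,M_n(R\langle\zeta\rangle),
\]
where $R\langle\zeta\rangle$ is the $p$-adic completion of $R[\zeta]$. As $m\ge2h$, the iterates of $\Psi$ starting at $\bfa$ stay in $M_n(R\DB\zeta)^\cJ$, and so does their limit. Applying $\Psi$ once more shows that the fixed point has the form
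\[
H_j=\bfa_j+v\,p^hQ_j(\zeta),\qquad Q_j\in M_n(R\langle\zeta\rangle).
\]

Now specialize along $R\to\cO_{E'}$, take $L_j$ as in Proposition \ref{prop:input}(3), and put $H_j^*=\bfb_j+p\,\omega_j\varphi(L_{j-1})\omega_j^{-1}$. This matrix is analytic on $|v|\le|p|$ and diagonal at $v=0$, and $L_j=\nba_{H_j^*}(A_j)$. So $H_j^*(0)$ is the diagonal of $L_j(0)$, and these values solve \eqref{eq:a}. Thus $H^*$ is a fixed point of $\Psi$, and it is the specialization of $H$. We conclude that $\nba_{H_j}(A_j)$ has at most a simple pole at $-p$ after every specialization.

Let $P_j$ be the remainder of $Q_j$ on division by $(\zeta+1)^h$, and put $C_j=\bfa_j+v\,p^hP_j(v/p)$. Since $\deg P_j<h$, this satisfies the required congruence. The matrix $A_j(H_j-C_j)A_j^{-1}$ has no pole at $-p$. So $\nba_{C_j}(A_j)=D_j\nba_{C_j}(g_j)D_j^{-1}$ has at most a simple pole after every specialization, and hence over the reduced flat ring $R$.
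\end{proof}

\subsection{Proof of Theorem \ref{thm:domain}}
Choose a basis over $R_0$ as in Lemma \ref{lem:symplectic}. Let $R$ be the completion of $T^\cJ_{R_0}$ along the identity section, a power series ring over $R_0$ in $f\dim T$ variables. Let $\beta$ be the translate of the chosen basis by the universal element of $T(R)^\cJ$. It still has the properties in Lemma \ref{lem:symplectic}, because $T\cdot\cU(\tilz_j)$ is stable under right multiplication by $T$. The ring $R$ is reduced, flat, and equidimensional of dimension $1+d+r$, where
\[
r=f\dim T+\dim G.
\]
Conditions (2) and (3) of Proposition \ref{prop:criterion} hold by Lemma \ref{lem:true} and Proposition \ref{prop:input}(3).

For condition (1), let $I\subset\fm$ be generated by $\varpi$, the coordinates of the $g_j$, and $f\dim T$ elements expressing that each $D_j\in T(R)$ equals its residual value. It suffices to show that the tangent space of $R/I$ has dimension at most $\dim G$. A tangent vector is determined by the specialization $(\rho_\varepsilon,\beta_\varepsilon)$ of $(\rho,\beta)$ to $\F[\varepsilon]$. Its Frobenius matrices are those of the residual basis $\ov\beta$, so matching the bases gives an isomorphism
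\[
\cM(\rho_\varepsilon)\simeq\cM(\rhobar)\otimes_\F\F[\varepsilon]
\]
lifting the identity. By Proposition \ref{prop:input}(2), it comes from an isomorphism $1+\varepsilon Y$ of $G_K$-representations. The matrix $Y$ determines $\rho_\varepsilon$ and $\beta_\varepsilon$. When $G=\GSp_n$, both bases have Gram matrices $J$, so the isomorphism respects the pairings up to an isomorphism of their rank one targets. Hence $1+\varepsilon Y$ is a similitude. In either case $Y\in\fg(\F)$. The tangent space therefore injects into the finite set $\fg(\F)$, which gives the bound.

By Proposition \ref{prop:criterion}, $R$ is a domain, and so is its subring $R_0$. \qed

\end{document}
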